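\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\SB}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\no}[1]{\Vert #1 \Vert}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Generators of shift invariant subspaces]{A Beurling Theorem For Subspaces Of Arbitrary Index In The Bloch And Bergman Spaces}
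\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30H30, 30H20, 47A15, 47B91}
\keywords{Bloch space, little Bloch space, Bergman spaces, invariant subspaces, index, generators, wandering subspaces}

\begin{document}

\begin{abstract}
We prove that every weak-star closed shift invariant subspace of index $N$ in the Bloch space is generated by $N$ functions. We prove the same for closed invariant subspaces of the little Bloch space and of the Bergman spaces $A^p$, $1<p<\infty$. Thus in all these spaces the index equals the least number of generators, as Aleman, Richter and Sundberg showed for the Hilbert space $A^2$. The generators are obtained by dividing a vector-valued function by an operator-valued Bergman inner function. The main estimate is that this division is bounded in the Bloch norm.
\end{abstract}

\maketitle

\section{Introduction \& main results}

Let $\D$ be the open unit disc and $\T$ its boundary, with normalized area measure $dA$ and normalized length $m$. The \textit{Bloch space} $\BB$ consists of the analytic functions in $\D$ with
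\[
\no{f}_*:=\sup_{z\in\D}(1-|z|^2)|f'(z)|<\infty ,
\]
and is normed by $|f(0)|+\no f_*$. The \textit{little Bloch space} $\BB_0$ is the subspace on which $(1-|z|^2)|f'(z)|\to0$ as $|z|\to1$. Its second dual is $\BB$, which gives $\BB$ a weak-star topology. The \textit{Bergman space} $A^p$ consists of the analytic functions in $L^p(dA)$.

In this paper \textit{closed} means weak-star closed in $\BB$, and norm closed in $\BB_0$ and $A^p$. An \textit{invariant subspace} is a closed subspace $E$ with $zE\subset E$, and its \textit{index} is
\[
\ind(E)=\dim(E/zE).
\]
We write $[g_1,g_2,\dots]$ for the smallest invariant subspace containing the listed functions. If $E=[g_1,\dots,g_k]$, then $zE+\operatorname{span}\{g_1,\dots,g_k\}$ is closed and invariant, so it equals $E$. Hence
\begin{equation}\label{easy}
\ind\,[g_1,\dots,g_k]\le k .
\end{equation}
We are concerned with the converse: is $E$ always generated by $\ind(E)$ functions?

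For the Hardy space this is part of Beurling's theorem \cite{Beu}, and for the Dirichlet space it is due to Richter \cite{R88}. In both spaces every non-zero invariant subspace has index one. Apostol, Bercovici, Foia\c{s} and Pearcy \cite{ABFP} found that $A^2$ has invariant subspaces of every index. Constructions in $A^p$ and in many other spaces followed \cite{H93,HRS,Bor,AB}. Recently Biehler \cite{Bie} showed that every index $N\in\{1,2,\dots,\infty\}$ occurs in $\BB_0$ and in $\BB$. His subspace of index $N$ is generated by $N$ lacunary series.

The basic structure theorem in the presence of large indices is that of Aleman, Richter and Sundberg \cite{ARS}: an invariant subspace $E$ of $A^2$ is generated by $E\ominus zE$, and hence by $\ind(E)$ functions. Shimorin \cite{S01,S03} extended it to the weights $(1-|z|^2)^\alpha$, $-1<\alpha\le1$, and this range is now known to be sharp \cite{LXY}. These results depend on orthogonality. For $p\ne2$, it is proved in \cite{ARS} that a subspace of $A^p$ which is already known to be singly generated is generated by its extremal function. Work on the structure of invariant subspaces of $\BB$ has likewise dealt with singly generated ones, notably the papers of Anderson, Fern\'andez and Shields \cite{AFS}, Brown and Shields \cite{BS}, and Limani and Nicolau \cite{LN}.

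We answer the question in these spaces, for every index.

\begin{theorem}\label{tB}
Let $E$ be a weak-star closed invariant subspace of $\BB$ of index $N\in\{1,2,\dots,\infty\}$. Then $E$ is generated by $N$ functions, and by no fewer.
\end{theorem}

\begin{theorem}\label{tB0}
Let $E$ be a closed invariant subspace of $\BB_0$ of index $N\in\{1,2,\dots,\infty\}$. Then $E$ is generated by $N$ functions, and by no fewer.
\end{theorem}

To our knowledge, these two theorems are new even for $N=1$. The same scheme, with different estimates, applies to all the reflexive Bergman spaces.

\begin{theorem}\label{tA}
Let $1<p<\infty$ and let $E$ be a closed invariant subspace of $A^p$ of index $N\in\{1,2,\dots,\infty\}$. Then $E$ is generated by $N$ functions, and by no fewer.
\end{theorem}

One cannot obtain these results by passing to the closure of $E$ in a Hilbert space of scalar functions, since that closure may be the whole space. We use a Hilbert space of a different kind. Let $\KK$ be a separable Hilbert space, and let $x_1,\dots,x_d:\D\to\KK$ be analytic and linearly independent at some point. We call
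\[
\SB=\{x:\D\to\KK \text{ analytic}\ :\ x\wedge x_1\wedge\dots\wedge x_d\equiv0\}
\]
a \textit{bundle of rank $d$}, and we call its elements \textit{sections}. The square area integrable sections form a Hilbert space $\MM$. Its wandering subspace $\WW=\MM\ominus z\MM$ has dimension at most $d$. The associated \textit{inner function} is
\[
G(z):\WW\to\KK,\qquad G(z)v=v(z).
\]
Our main estimate is the following division theorem, in which $\BB(\KK)$ and $\BB_0(\KK)$ denote the $\KK$-valued Bloch spaces.

\begin{theorem}\label{tD}
Every $f\in\SB\cap\BB(\KK)$ can be written uniquely as $f=GF$ with $F:\D\to\WW$ analytic. There is an absolute constant $C$ such that, with $G_r(z)=G(rz)$,
\[
\no F_*\le C\no f_*\qquad\text{and}\qquad \sup_{0<r<1}\no{G_rF}_*\le C\no f_* .
\]
If $f\in\BB_0(\KK)$, then $F\in\BB_0(\WW)$.
\end{theorem}

Given $E$, we collect a sequence with dense span in $E$ into one $\ell^2$-valued function $f$. The functionals on $E/(z-\lambda)E$, applied to $f$, give a bundle of rank at most $\ind(E)$. The generators are the coordinates of $F=G^{-1}f$. Theorem \ref{tD} shows that they generate a subspace containing $E$, and a duality argument shows that they belong to $E$.

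\begin{remark}
The theorems say that an invariant subspace of index $N$ is the closed span of $N$ singly generated subspaces. So the form of the examples in \cite{Bie} is the general one. The weak-star topology is needed in Theorem \ref{tB}, since $\BB$ itself has index one and is not norm separable. Our proof of Theorem \ref{tA} does not reach $p=1$.
\end{remark}

Section 2 contains the Hilbert space theory that we need. Theorem \ref{tD} is proved in Section 3, Theorems \ref{tB} and \ref{tB0} in Section 4, and Theorem \ref{tA} in Section 5.

\section{Division by wandering subspaces}

This section adapts to bundles the theory of contractive divisors of Hedenmalm \cite{H91}, of Duren, Khavinson, Shapiro and Sundberg \cite{DKSS}, and of \cite{ARS,S01,S03}. We include proofs because we need vector-valued and weighted versions.

\subsection{Preliminary results}

We write $|\cdot|$ for the norm of the Hilbert space in which a function takes its values, and $M_1(r,y)=\int_\T|y(r\zeta)|\,dm(\zeta)$. Let $dA_\alpha=(1+\alpha)(1-|z|^2)^\alpha dA$. Let $A^2_\alpha(\KK)$ be the corresponding $\KK$-valued Bergman space, with norm $\no\cdot_\alpha$. We put $\Delta=\partial\bar\partial$ and
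\[
\varphi_w(z)=\frac{w-z}{1-\bar wz},\qquad b=b(z,w)=\frac{1-|w|^2}{1-\bar wz},\qquad
u=u(z,w)=1-|\varphi_w(z)|^2 .
\]
Note that $\re b>0$, that $\frac12(1-|w|^2)\le|b|\le2$, and that $1-b=\bar w\varphi_w(z)$. Also
\begin{equation}\label{rad}
|b(rz,w)|\le2|b(z,w)|,\qquad 0\le r\le1 .
\end{equation}

For $0\le\alpha\le1$ the function $\Omega_\alpha(\xi)=\int_0^\xi\frac{1-s^{1+\alpha}}{1-s}\,ds$ is analytic in $\re\xi>0$. Define
\[
\Lambda_\alpha(z,w)=\log|\varphi_w(z)|^2+2\re\Omega_\alpha(b)-\Omega_\alpha(1-|w|^2).
\]
Up to normalization, this is the logarithm of the modulus of Djrbashian's canonical factor. For $w\ne0,z$ we have
\begin{equation}\label{Lam}
\Lambda_\alpha(z,w)=\int_0^{1-|w|^2}\frac{s^{1+\alpha}}{1-s}\,ds-2\re\int_0^{b}\frac{s^{1+\alpha}}{1-s}\,ds ,
\end{equation}
where the path lies in the right half-plane and avoids $1$. Let $L(z,w)=\log|\varphi_w(z)|^{-2}$ if $|\varphi_w(z)|<\frac12$, and $L(z,w)=0$ otherwise. Using \eqref{Lam} when $|b|\le\frac14$ and the definition when $|b|>\frac14$, we get
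\begin{equation}\label{size}
|\Lambda_\alpha+L|\le C|b|^{2+\alpha}.
\end{equation}

\begin{lemma}\label{lid}
Let $0\le\alpha\le1$, and let $v\in A^2_\alpha(\KK)$ be orthogonal to $z^kv$ for all $k\ge1$. Then
\[
|v(z)|^2=\no v_\alpha^2+\int_\D\Lambda_\alpha(z,w)|v'(w)|^2\,dA(w),\qquad z\in\D .
\]
\end{lemma}

\begin{proof}
Fix $z$. The $\bar\partial_w$-derivative of the second integral in \eqref{Lam} is
\[
-\frac{(1-|w|^2)^{1+\alpha}}{\bar w(1-\bar wz)^{2+\alpha}},
\]
and the first integral is the case $z=0$ of the second. Moreover, $\Lambda_\alpha(z,w)-\log|w-z|^2$ is smooth in $w\in\D$. Hence, as measures,
\[
\Delta_w\Lambda_\alpha\,dA=\delta_z-h\,dA_\alpha,\qquad h(w)=2\re\,(1-\bar wz)^{-2-\alpha}-1 .
\]
The function $\Lambda_\alpha(z,\cdot)$ and its gradient vanish on $\T$. Apply Green's formula to $|v(rw)|^2$ and let $r\to1$. This is permitted by \eqref{size}, since $v'\in A^2_{2+\alpha}(\KK)$. We get
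\[
\int\Lambda_\alpha|v'|^2dA=|v(z)|^2-\int h|v|^2dA_\alpha .
\]
Since $h$ is harmonic near $\overline\D$ and $h(0)=1$, the orthogonality assumption shows that the last integral is $\no v_\alpha^2$.
\end{proof}

For $\alpha=0$ and $\alpha=1$ we also use two explicit Green functions. The first is the classical biharmonic one, and the second is due to Hedenmalm (see \cite{H94,HP}). With $s=1-|z|^2$ and $t=1-|w|^2$, they are
\begin{align*}
\Gamma_0(z,w)&=|z-w|^2\log|\varphi_w(z)|^2+st=|1-\bar wz|^2\sum_{k\ge2}\frac{u^k}{k(k-1)},\\
\Gamma_1(z,w)&=\tfrac12(4-|z+w|^2)\,\Gamma_0(z,w)+\tfrac14s^2t^2-s^2t\re b\\
&=\tfrac12(4-|z+w|^2)|1-\bar wz|^2\sum_{k\ge3}\frac{u^k}{k(k-1)}+\tfrac14s^2t^2u .
\end{align*}
Both vanish for $z\in\T$, together with their gradients. Direct differentiation gives $\Delta_z\Gamma_\alpha=(1+\alpha)(1-|z|^2)^\alpha\Lambda_\alpha$. So for $y$ analytic near $\overline\D$,
\begin{equation}\label{green}
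\int_\D\Lambda_\alpha(z,w)|y(z)|^2\,dA_\alpha(z)=\int_\D\Gamma_\alpha(z,w)|y'(z)|^2\,dA(z),\qquad\alpha=0,1 .
\end{equation}
The series, together with $4-|z+w|^2\ge2s$, give
\begin{equation}\label{low}
\Gamma_0\ge\tfrac12(1-|z|^2)^2|b|^2,\qquad
\Gamma_1\ge\frac{(1-|z|^2)^4(1-|w|^2)^3}{6|1-\bar wz|^4}.
\end{equation}

The next lemma will let us move a section into a Bergman space by dividing it by a scalar function.

\begin{lemma}\label{lH}
Let $0<\gamma<\gamma'$ and $B>0$. Let $y:\D\to\KK$ be analytic with $M_1(r,y)\le B(1-r)^{-\gamma}$ for all $r<1$. Then there is a zero-free scalar analytic function $H$ with $H(0)=1$ and
\[
|y(z)/H(z)|\le C(\gamma,\gamma')\,B\,(1-|z|)^{-\gamma'} .
\]
\end{lemma}

\begin{proof}
Let $r_k=1-2^{-k}$, and for $k\ge1$ let $h_k$ be the Poisson integral of $\zeta\mapsto|y(r_k\zeta)|$. For $|z|\le r_{k-1}$, subharmonicity and Harnack's inequality give $|y(z)|\le h_k(z/r_k)\le Ch_k(z)$. The positive harmonic function $h=B+\sum_k2^{-k\gamma'}h_k$ therefore satisfies
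\[
h(0)\le CB,\qquad |y(z)|\le C(1-|z|)^{-\gamma'}h(z).
\]
Take $H$ with $\re H=h/h(0)$ and $H(0)=1$.
\end{proof}

\subsection{The division inequality}

Let $\SB$ be a bundle of rank $d$ and let $0\le\alpha\le1$. Put
\[
\MM=\SB\cap A^2_\alpha(\KK),\qquad \WW=\MM\ominus z\MM,\qquad G(z)v=v(z)\quad(v\in\WW).
\]
If $x\in\MM$ and $x(a)=0$, then $x/(z-a)\in\MM$. In particular $G(0)$ is injective. Any $d+1$ sections are linearly dependent outside a discrete set, and hence everywhere. Therefore
\[
\dim\WW\le d .
\]
Since $G(z)$ is injective near $0$, an analytic $X:\D\to\WW$ is determined by $GX$.

\begin{proposition}\label{pdiv}
Let $\alpha\in\{0,1\}$. Then $G(z)$ is injective for all $z\in\D$. Every $x\in\MM$ equals $GX$ for an analytic $X:\D\to\WW$, and
\begin{equation}\label{div}
\no X_\alpha^2+\iint\Gamma_\alpha(z,w)|G'(w)X'(z)|^2\,dA(z)\,dA(w)\le\no x_\alpha^2 .
\end{equation}
\end{proposition}

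\begin{proof}
Consider first any invariant subspace whose wandering subspace is finite dimensional and consists of functions analytic near $\overline\D$. Let $G$ be its inner function, and let $X$ be analytic near $\overline\D$. Apply Lemma \ref{lid} to $v=X(z)$ at the point $z$, integrate against $dA_\alpha(z)$, and use \eqref{green}. This gives
\begin{equation}\label{eq}
\no{GX}_\alpha^2=\no X_\alpha^2+\iint\Gamma_\alpha(z,w)|G'(w)X'(z)|^2\,dA(z)\,dA(w)\ge\no X^2_\alpha .
\end{equation}

We approximate $\MM$ by such subspaces. Since $\MM=\WW+z\WW+\dots+z^{n-1}\WW+z^n\MM$, the first $n$ Taylor coefficients of all elements of $\MM$ lie in a finite dimensional subspace $\KK_n\subset\KK$. Let $\MM_n$ be the set of functions in $A^2_\alpha(\KK_n)$ that agree modulo $z^n$ with an element of $\MM$. It is invariant and contains $z^nA^2_\alpha(\KK_n)$. So its wandering subspace $\WW_n$ has dimension $\dim\KK_n$ and consists of polynomials. Its inner function $G_n$ is a square matrix polynomial.

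We claim that $G_n(a)$ is invertible for $0<|a|\le1$. Suppose that $0\ne v\in\WW_n$ and $v(a)=0$. If $|a|=1$, then $\no{kv}_\alpha\to0$ as $k$ runs through the normalized reproducing kernels at points tending to $a$. This contradicts \eqref{eq}. If $|a|<1$, let $g=1-b(\cdot,a)^{2+\alpha}$. This function spans the wandering subspace of $\{h\in A^2_\alpha:h(a)=0\}$, and $\no g_\alpha^2=g(0)<1$. Since $\re b>0$, its only zero in $\overline\D$ is a simple one at $a$. The function $y=g(0)v/g$ satisfies $y-v\in z\MM_n$, so $\no y_\alpha\ge\no v_\alpha$. But \eqref{eq}, applied to $g$ and to each coordinate of $y$, gives $\no y_\alpha\le\sqrt{g(0)}\,\no v_\alpha$. This contradiction proves the claim.

Hence $z^kG_n^{-1}$ is analytic near $\overline\D$ for some $k$. Let $x\in\MM$, and let $x_{(n)}\in\MM_n$ be its Taylor polynomial of degree $n-1$. We can write $x_{(n)}=G_nP+z^kQ$ with polynomials $P$ and $Q$. So $X_n=G_n^{-1}x_{(n)}$ is analytic near $\overline\D$. It satisfies \eqref{eq}, with left-hand side at most $\no x_\alpha^2$.

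Regard the $X_n$ as functions with values in $A^2_\alpha(\KK)$. A subsequence converges weakly to some $X$. We check that $X(z)\in\WW$. Let $v$ be a weak limit of vectors $v_n\in\WW_n$. It is a section, because $v_n\wedge x_1\wedge\dots\wedge x_d$ vanishes to order $n$ at $0$. It is orthogonal to $zy$ for each $y\in\MM$, because $v_n\perp zy_{(n)}$ and $y_{(n)}\to y$ in norm. So $v\in\WW$.

Evaluations of functions and of their derivatives are weakly continuous. Thus $G(z)X(z)=x(z)$, and $G_n'(w)X_n'(z)\to G'(w)X'(z)$ weakly. Fatou's lemma gives \eqref{div}.

Finally, let $v\in\WW$ vanish at $a\in\D$. Write $v/(z-a)=GX$. By uniqueness $(z-a)X(z)$ is the constant $v$, so $v=0$.
\end{proof}

\begin{corollary}\label{cw}
In Proposition \ref{pdiv}, let $\varrho(z)=|k(z)|^2(1-|z|^2)^{-\eps}$, where $\eps>0$ and $k\in H^\infty$. Then
\[
\int|X|^2\varrho\,dA_\alpha+\eps\iint\frac{\Gamma_\alpha(z,w)\varrho(z)}{(1-|z|^2)^2}|G'(w)X(z)|^2\,dA(z)\,dA(w)\le\int|x|^2\varrho\,dA_\alpha .
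\]
\end{corollary}

\begin{proof}
Write $(1-|z|^2)^{-\eps}=\sum c_j|z|^{2j}$ with $c_j>0$. Apply \eqref{div} to $z^jkx$, multiply by $c_j$, and sum. For analytic $y$, the function $\log|ky|^2$ is subharmonic. Since $\Delta e^h\ge e^h\Delta h$, it follows that
\begin{equation}\label{logsub}
\sum_jc_j|(z^jky)'|^2=\Delta(\varrho|y|^2)\ge\frac{\eps\varrho|y|^2}{(1-|z|^2)^2}.
\end{equation}
Use this with $y=G'(w)X$.
\end{proof}

\section{Division in the Bloch space}

In this section $\alpha=0$ and $f\in\SB\cap\BB(\KK)$. Bloch functions grow at most logarithmically, so $f\in\MM$. By Proposition \ref{pdiv}, $f=GF$.

We have $\Lambda_0=|zb|^2-\sigma$, where
\[
\sigma=\log\frac1{1-u}-u,\qquad \tfrac12u^2\le\sigma\le Cu^2+L .
\]
Define
\[
Y_w(z)=z\,b(z,w)\,G'(w)F(z),\qquad T(z)=\int_\D\sigma(z,w)|G'(w)F(z)|^2\,dA(w).
\]
Then $Y(z)=(Y_w(z))_{w\in\D}$ is an analytic function of $z$ with values in $L^2(dA;\KK)$. Lemma \ref{lid}, applied to $v=F(z)$, says that
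\begin{equation}\label{key}
|F|^2+|Y|^2=|f|^2+T\qquad\text{in }\D .
\end{equation}
We shall average this identity against measures concentrated near $\T$. For such measures the error $T$ can be absorbed by the oscillation of $Y$ and by point values of $T$.

For $0<\delta\le\frac12$ and $\lambda\in\D$ let
\[
d\nu_\lambda(z)=\delta\,u(z,\lambda)^{1+\delta}\,\frac{dA(z)}{(1-|z|^2)^2}.
\]
This is the image of the probability measure $dA_{\delta-1}$ under $\varphi_\lambda$. For analytic $Z\in L^2(\nu_0)$ put
\[
\NN_\lambda(Z)=\int|Z-Z(\lambda)|^2d\nu_\lambda=\int|Z|^2d\nu_\lambda-|Z(\lambda)|^2 .
\]
By M\"obius invariance and the logarithmic growth bound,
\begin{equation}\label{osc}
c(1-|\lambda|^2)^2|Z'(\lambda)|^2\le\NN_\lambda(Z)\le C(\delta)\no Z_*^2 .
\end{equation}
If $Z$ is a little Bloch function, dominated convergence gives $\NN_\lambda(Z)\to0$ as $|\lambda|\to1$.

Corollary \ref{cw} with $k=1$ and $\eps=1-\delta$, together with \eqref{low}, shows that $F,Y\in L^2(\nu_0)$. Hence the function
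\[
\Phi(\lambda)=\NN_\lambda(F)+\NN_\lambda(Y)+T(\lambda)
\]
is locally bounded. By \eqref{key},
\begin{equation}\label{Phi}
\Phi(\lambda)=\NN_\lambda(f)+\int T\,d\nu_\lambda .
\end{equation}

Write $\lambda=(1-h)\zeta$ with $0<h\le1$ and $\zeta\in\T$. Let $J\ge0$ be the least integer with $2^Jh\ge1$. For $0\le j\le J$ put $h_j=\min(2^jh,1)$ and $\lambda_j=(1-h_j)\zeta$.

\begin{lemma}\label{labs}
There is an absolute constant $C_0$, independent of $\delta$, such that
\[
\int T\,d\nu_\lambda\le C_0\,\delta\sum_{j=0}^J2^{-j}\Phi(\lambda_j).
\]
\end{lemma}

We first deduce the theorem and then prove the lemma.

\begin{proof}[Proof of Theorem \ref{tD}]
Fix $\delta$ with $C_0\delta\le\frac14$. Since $|\lambda_j|\le|\lambda|$, \eqref{osc}, \eqref{Phi} and Lemma \ref{labs} give
\[
\sup_{|\lambda|\le R}\Phi(\lambda)\le C\no f_*^2+\tfrac12\sup_{|\lambda|\le R}\Phi(\lambda),\qquad R<1 .
\]
So $\Phi\le C\no f_*^2$, and therefore
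\begin{equation}\label{all}
\no F_*^2+\no Y_*^2+\sup_\D T\le C\no f_*^2 .
\end{equation}
Suppose that $f\in\BB_0(\KK)$. For fixed $j$ we have $|\lambda_j|\to1$ as $|\lambda|\to1$. As $\Phi$ is bounded, the same relations give $\limsup_{|\lambda|\to1}\Phi\le\frac12\limsup_{|\lambda|\to1}\Phi$. Thus $F\in\BB_0(\WW)$.

It remains to estimate $(G_rF)'(z)=rG'(rz)F(z)+G(rz)F'(z)$. Since $u^2\le2\sigma$,
\[
I(z):=\int_\D\frac{|b(z,w)|^2}{|1-\bar wz|^2}|G'(w)F(z)|^2\,dA(w)\le\frac{2T(z)}{(1-|z|^2)^2}.
\]
On the disc $|\varphi_{rz}(w)|<\frac12$, both $1-|w|$ and $|1-\bar wz|$ are comparable to $1-r|z|$. The sub-mean value inequality in $w$ therefore gives $|G'(rz)F(z)|^2\le CI(z)$.

Next apply Lemma \ref{lid} to $v=F'(z)$ at the point $rz$, and use \eqref{rad}. We get
\[
|G(rz)F'(z)|^2\le|F'(z)|^2+4\int_\D|z\,b(z,w)G'(w)F'(z)|^2\,dA(w).
\]
Here
\[
z\,b(z,w)G'(w)F'(z)=Y_w'(z)-\frac{b(z,w)}{1-\bar wz}G'(w)F(z),
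\]
so the last integral is at most $2|Y'(z)|^2+2I(z)$. Now \eqref{all} gives $\no{G_rF}_*\le C\no f_*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{labs}]
All constants in this proof are absolute. Put
\[
\theta(z,w)=\frac{(1-|z|^2)^2}{|1-\bar wz|^2},\qquad T_1(z)=\int_\D\theta(z,w)|Y_w(z)|^2\,dA(w).
\]
Since $\theta|Y_w|^2=|z|^2u^2|G'(w)F|^2$, we have $T_1\le2T$.

\smallskip
\textit{Step 1: replacing $T$ by $T_1$.} Fix $w$ and let $y=G'(w)F$. The function $u(\cdot,w)$ and the density of $\nu_\lambda$ vary by bounded factors on hyperbolic discs of bounded radius. By subharmonicity, the supremum of $|y|^2$ on $\{|\varphi_w|<\frac12\}$ is at most a constant times its mean on $\{|\varphi_w|<\frac34\}$. Likewise, its supremum on $\{|z|<\frac12\}$ is at most a constant times its mean on $\{\frac12<|z|<\frac34\}$. These two facts give, in turn,
\[
\int\sigma|y|^2d\nu_\lambda\le C\int u^2|y|^2d\nu_\lambda\le C\int|z|^2u^2|y|^2d\nu_\lambda .
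\]
Integrating in $w$, we obtain $\int T\,d\nu_\lambda\le C\int T_1\,d\nu_\lambda$.

\smallskip
\textit{Step 2: a Hardy inequality.} For $w,\mu\in\D$ and analytic $Z$ we claim that
\begin{equation}\label{hardy}
\int\theta(z,w)|Z(z)|^2\,d\nu_\mu(z)\le C\delta\int|Z|^2\,d\nu_\mu .
\end{equation}
Replacing $Z$ by $(1-\bar\mu z)^{-1-\delta}Z$, we may assume that $\mu=0$. Uniformly in $\delta$,
\[
\int|z|^{2n}d\nu_0\asymp(n+1)^{-\delta},\qquad\int|z|^{2n}(1-|z|^2)^{1+\delta}dA\asymp(n+1)^{-2-\delta}.
\]
Let $Z=\sum a_kz^k$, and expand $Z/(1-\bar wz)$ in a power series. The left-hand side of \eqref{hardy} is at most
\[
C\delta\sum_n\Big(\frac1{n+1}\sum_{k\le n}\frac{|a_k|}{(k+1)^{\delta/2}}\Big)^2\le4C\delta\sum_k\frac{|a_k|^2}{(k+1)^{\delta}},
\]
by Hardy's inequality for sequences. This proves \eqref{hardy}.

\smallskip
\textit{Step 3: localization.} Partition $\D$ into the sets
\[
S_0=\{|z-\zeta|<2h\},\qquad S_j=\{2^jh\le|z-\zeta|<2^{j+1}h\},\quad1\le j\le J .
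\]
On $S_j$ we have $|1-\bar\lambda z|\asymp|1-\bar\lambda_jz|\asymp h_j$. Hence $\nu_\lambda\le C2^{-j}\nu_{\lambda_j}$ on $S_j$. Also $|z-\lambda_j|\le5h_j$ on $S_j$, and
\begin{equation}\label{const}
\int_{S_j}\theta(z,w)\,d\nu_{\lambda_j}(z)\le\frac{C\delta}{h_j}\int_{S_j}\frac{1-|z|}{|1-\bar wz|^2}\,dA(z)\le C\delta\,\theta(\lambda_j,w).
\end{equation}
Indeed, if $|1-\bar w\lambda_j|\ge10h_j$, then $|1-\bar wz|\asymp|1-\bar w\lambda_j|$ on $S_j$, and the last inequality is clear. Otherwise $\theta(\lambda_j,w)\ge c$, and the middle integral is at most $\int_{S_j}|z-w|^{-1}dA\le Ch_j$.

Now split $Y_w=(Y_w-Y_w(\lambda_j))+Y_w(\lambda_j)$. Apply \eqref{hardy} to the first term and \eqref{const} to the second, and integrate in $w$. This gives
\[
\int_{S_j}T_1\,d\nu_\lambda\le C\delta\,2^{-j}\big(\NN_{\lambda_j}(Y)+T_1(\lambda_j)\big)\le C\delta\,2^{-j}\Phi(\lambda_j).
\]
Summing over $j$ and using Step 1 completes the proof.
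\end{proof}

\begin{remark}
The proof uses only Lemma \ref{lid} and inequality \eqref{div}. For an index one invariant subspace of the scalar space $A^2$, with extremal function $G$, this inequality is proved in \cite{ARS}. So $\no{f/G}_*\le C\no f_*$ for every Bloch function $f$ in such a subspace. In particular, Hedenmalm's contractive zero divisors are bounded divisors in $\BB$ and in $\BB_0$.
\end{remark}

\section{Invariant subspaces in the Bloch and little Bloch spaces}

\subsection{Duality}

Let $\II$ be the space of analytic $\phi$ with $\phi'\in A^1$. By \cite{ACP}, we have $\BB_0^*=\II$ and $\II^*=\BB$ under the pairing
\[
\langle g,\phi\rangle=\lim_{r\to1}\int_\T g(r\zeta)\overline{\phi(r\zeta)}\,dm(\zeta).
\]
The map $\phi\mapsto(z\phi)'$ converts it into the area pairing with $A^1$ used in \cite{Bie}. A bounded, pointwise convergent sequence converges weak-star in $\BB$. It converges weakly in $\BB_0$ if its terms and its limit lie there.

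For a scalar or vector-valued Bloch function $g$ and $\phi\in\II$, set
\[
P_\phi g(\lambda)=\overline{\phi(\lambda)}g(\lambda)+\int_\D\overline{\phi'(z)}\,g'(z)\log\frac1{|\varphi_\lambda(z)|^2}\,dA(z).
\]
By Green's formula, $P_\phi g$ is the locally uniform limit, as $r\to1$, of the Poisson integrals of $\overline{\phi(r\zeta)}g(r\zeta)$. So it is harmonic, and for $k\ge0$ the coefficient of $\bar\lambda^k$ in its expansion is $\langle z^kg,\phi\rangle$. Multiplying $g$ by $z$ shifts all the coefficients by one place. Consequently, if $\phi$ annihilates $[g]$, then
\begin{equation}\label{P}
P_\phi g\text{ is analytic},\qquad P_\phi g(0)=0,\qquad P_\phi(zg)=zP_\phi g .
\end{equation}

The definition is conformally invariant. Thus, with $\psi_\lambda=\phi\circ\varphi_\lambda-\phi(\lambda)$,
\begin{equation}\label{mob}
\big(P_\phi g-\overline{\phi(\lambda)}g\big)\circ\varphi_\lambda=P_{\psi_\lambda}(g\circ\varphi_\lambda).
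\end{equation}
Put $\tau(\lambda)=\no{\psi_\lambda'}_{L^1}=\int|\phi'||\varphi_\lambda'|\,dA$. By dominated convergence,
\begin{equation}\label{tau}
M_1(r,\tau)=\int_\D|\phi'(z)|\frac{1-r^2}{1-r^2|z|^2}\,dA(z)\longrightarrow0\qquad(r\to1).
\end{equation}
For $\psi\in\II$, subharmonicity of $|\psi'|$ gives
\begin{equation}\label{logint}
\int_\D\frac{|\psi'(z)|}{1-|z|^2}\log\frac1{|z|^2}\,dA(z)\le C\no{\psi'}_{L^1}.
\end{equation}
Evaluating \eqref{mob} at $0$, we conclude that
\begin{equation}\label{near}
|P_\phi g(\lambda)-\overline{\phi(\lambda)}g(\lambda)|\le C\no g_*\tau(\lambda).
\end{equation}

The next lemma shows that this estimate survives division by $G$. Here $G$ is the inner function of $\SB$ for $\alpha=0$.

\begin{lemma}\label{lnear}
Let $f=GF\in\SB\cap\BB(\KK)$ and $\phi\in\II$. Suppose that $P_\phi f$ is analytic and belongs to $\SB$. Then $P_\phi f=GX$ with $X$ analytic, and
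\[
|X(\lambda)-\overline{\phi(\lambda)}F(\lambda)|\le C\no f_*\tau(\lambda),\qquad\lambda\in\D .
\]
\end{lemma}

\begin{proof}
Fix $\lambda$, and put $g=f\circ\varphi_\lambda$ and $\psi=\psi_\lambda$. Consider the section $x=P_\phi f-\overline{\phi(\lambda)}f$. By \eqref{mob}, $y:=x\circ\varphi_\lambda=P_\psi g$.

Let $y_1=P_\psi(g-g(0))=y-\bar\psi g(0)$. Since $\psi(0)=0$, we have $M_1(r,\psi)\le C\tau(\lambda)$. The mean of $\log|\varphi_\mu(z)|^{-2}$ over $|\mu|=r$ is at most $\log|z|^{-2}$. Together with \eqref{logint} and the growth bound for $g-g(0)$, this gives
\[
M_1(r,y_1)\le C\no f_*\tau(\lambda)\log\frac e{1-r}.
\]
The function $\bar\psi$ has only negative frequencies, so $y(rz)=\int_\T y_1(r\zeta)(1-\bar\zeta z)^{-1}dm(\zeta)$. Hence $M_1(r^2,y)\le C\log\frac e{1-r}\,M_1(r,y_1)$, and so
\[
M_1(r,y)\le C\no f_*\tau(\lambda)(1-r)^{-1/4}.
\]

Lemma \ref{lH}, with $\gamma'=\frac13$, provides a zero-free $H$ with $H(0)=1$ and $\no{y/H}_0\le C\no f_*\tau(\lambda)$. The section $\varphi_\lambda'\,x/(H\circ\varphi_\lambda)$ has norm $\no{y/H}_0$, so it belongs to $\MM$. Applying Proposition \ref{pdiv} to it, we find that $x=GX_\lambda$ with $X_\lambda$ analytic, and that
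\[
|X_\lambda(\lambda)|\le\no{(X_\lambda\circ\varphi_\lambda)/H}_0\le\no{y/H}_0 .
\]
By uniqueness, $X=X_\lambda+\overline{\phi(\lambda)}F$ does not depend on $\lambda$. This proves the lemma.
\end{proof}

\subsection{Construction of the generators}

In $\BB$, $\BB_0$ and $A^p$, multiplication by $z-\lambda$ is bounded below for every $\lambda\in\D$. Stability of the semi-Fredholm index then gives (see \cite{R87})
\begin{equation}\label{fred}
\dim E/(z-\lambda)E=\ind(E),\qquad\lambda\in\D .
\end{equation}
The idea of viewing these quotients as a holomorphic bundle goes back to Cowen and Douglas \cite{CD}. We also note that an invariant subspace is stable under multiplication by functions analytic near $\overline\D$, since the shift has spectral radius one.

\begin{proof}[Proof of Theorem \ref{tB}]
The unit ball of $E$ is weak-star compact and metrizable. So there is a sequence $(f_j)$ whose span is weak-star dense in $E$. By \eqref{easy}, this settles the case $N=\infty$. Also by \eqref{easy}, for $N<\infty$ it suffices to find at most $N$ generators.

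Normalize so that $\sum_j\no{f_j}_\BB<\infty$. Then $f=(f_j)\in\BB(\ell^2)$. Let $E^\perp\subset\II$ be the annihilator of $E$. By \eqref{P}, the functions
\[
f\qquad\text{and}\qquad P_\phi f,\quad\phi\in E^\perp,
\]
are analytic. The value of each of them at $\lambda$ has the form $(\ell(f_j))_j$, where $\ell$ is a linear functional on $E$ that vanishes on $(z-\lambda)E$. By \eqref{fred}, these values span a space of dimension at most $N$. Choose a point where this dimension is largest, and members $x_1,\dots,x_d$ of the family whose values form a basis there. They define a bundle $\SB$ of rank $d\le N$ that contains the whole family.

By Theorem \ref{tD}, $f=GF$ with $F\in\BB(\WW)$. Let $F_1,\dots,F_n$ be the coordinates of $F$ in an orthonormal basis of $\WW$, so that $n\le N$. We claim that $E=[F_1,\dots,F_n]$.

Each coordinate of $G_rF$ is a combination of the $F_i$ with coefficients analytic near $\overline\D$. By Theorem \ref{tD}, the $j$-th coordinate converges weak-star to $f_j$ as $r\to1$. Thus $E\subset[F_1,\dots,F_n]$.

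Conversely, let $\phi\in E^\perp$, and write $P_\phi f=GX$ as in Lemma \ref{lnear}. Since $P_\phi f(0)=0$ and $G(0)$ is injective, $X(0)=0$. Lemma \ref{lnear} and \eqref{near}, the latter applied to $F$, give
\[
|P_\phi F-X|\le C\no f_*\,\tau\qquad\text{in }\D .
\]
The function $P_\phi F-X$ is harmonic, and by \eqref{tau} its integral means tend to $0$. So it vanishes identically. In particular $P_\phi F(0)=0$, that is, $\langle F_i,\phi\rangle=0$ for all $i$. As $E$ is weak-star closed, $F_1,\dots,F_n\in E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tB0}]
Repeat the preceding proof with a sequence $(f_j)$ whose span is norm dense in $E$. Now $f\in\BB_0(\ell^2)$, so $F_i\in\BB_0$ by Theorem \ref{tD}. The coordinates of $G_rF$ converge weakly to the $f_j$. Since closed subspaces are weakly closed, $E\subset[F_1,\dots,F_n]$. The reverse inclusion follows as before, because $\BB_0^*=\II$.
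\end{proof}

\section{Invariant subspaces in the Bergman spaces}

The sections that arise from $A^p$ have integral means of order about $(1-r)^{-1/p}$. For $p$ near $1$ we must therefore take $\alpha$ near $1$. In this section $0<\beta<\alpha<1$, constants may depend on the exponents, and $G$ is the inner function of $\SB\cap A^2_\alpha(\KK)$.

\subsection{A maximal estimate}

\begin{lemma}\label{lpos}
There are $c,\eps_0>0$ such that $\Lambda_\alpha(z,w)\ge c|b|^{2+\alpha}$ whenever $1-|z|\le\eps_0|1-\bar wz|$.
\end{lemma}

\begin{proof}
By rotation and continuity, we may take $0<w<1$. Differentiation gives $\partial_z\Lambda_\alpha=b^{2+\alpha}/(z-w)$. So for $z=e^{it}$,
\[
-\frac d{dt}\Lambda_\alpha=\frac{2|b|^2\im(b^{1+\alpha})}{1-w^2}.
\]
This formula also holds for $\alpha=0$, and $\Lambda_0=|b|^2$ on $\T$. For $0<t<\pi$ we have $0<\arg b<\pi/2$. Since $\alpha<1$, it follows that $\im(b^{1+\alpha})\ge c|b|^\alpha\im b$. Therefore
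\[
-\frac d{dt}\Lambda_\alpha\ge-c\,\frac d{dt}|b|^{2+\alpha}\ge0,\qquad0<t<\pi .
\]
At $t=\pi$ we have $b=1-w$, and \eqref{Lam} gives
\[
\Lambda_\alpha(-1,w)=2\int_w^1(1-s)^{1+\alpha}\,\frac{(1+s)^{1+\alpha}-1}s\,ds\ge\frac{2}{2+\alpha}(1-w)^{2+\alpha}.
\]
Integrating from $\pi$ and using symmetry in $t$, we obtain the inequality for $z\in\T$.

Now let $1-|z|\le\eps_0|1-\bar wz|$ with $\eps_0$ small. For $z'$ on the segment from $z$ to $z/|z|$, both $|z'-w|$ and $|1-\bar wz'|$ are comparable to $|1-\bar wz|$. By the formula for $\partial_z\Lambda_\alpha$, the function $\Lambda_\alpha$ changes by at most $C\eps_0|b|^{2+\alpha}$ along this segment. The lemma follows.
\end{proof}

\begin{proposition}\label{pmax}
The operator $G(z)$ is injective for all $z\in\D$. Let $0<\gamma<(1+\beta)/2$, $\lambda\in\D$ and $x\in\SB$. Suppose that $M_1(r,x\circ\varphi_\lambda)\le B(1-r)^{-\gamma}$ for all $r<1$. Then $x=GX$ with $X$ analytic, and
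\[
|X(\lambda)|+\sup_{0<r<1}|G(r\lambda)X(\lambda)|\le CB .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lH} to $x\circ\varphi_\lambda$ with $\gamma<\gamma'<(1+\beta)/2$, and divide $x$ by $H\circ\varphi_\lambda$. This factor is zero-free and equals $1$ at $\lambda$. So we may assume that $\no{x\circ\varphi_\lambda}_\beta\le CB$. Then $x\in A^2_\beta(\KK)\subset A^2_\alpha(\KK)$.

Choose $\kappa(z)=(a_jz^j)_{j\ge0}$, with $a_j>0$, such that $|\kappa(z)|^2=\frac{1+\alpha}2(1-|z|^2)^{\alpha-1}$. The map $y\mapsto y\otimes\kappa$ is an isometry of $A^2_\alpha(\KK)$ into $A^2_1(\KK\otimes\ell^2)$ that commutes with the shift. It carries $\SB$ onto the bundle defined by $x_1\otimes\kappa,\dots,x_d\otimes\kappa$. The inner function of that bundle for the weight exponent $1$ is therefore $G\otimes\kappa$. Proposition \ref{pdiv} now shows that $G(z)$ is injective and that $x=GX$.

Put $v=X(\lambda)\in\WW$ and $h=1-|\lambda|$. Apply Corollary \ref{cw} to $x\otimes\kappa$, with weight exponent $1$, $\eps=\alpha-\beta$ and $k=(\varphi_\lambda')^{1+\beta/2}$. The right-hand side is a constant times $\no{x\circ\varphi_\lambda}_\beta^2$. On the left, keep only those $z$ with $|\varphi_\lambda(z)|<\frac12$; for these, $\varrho(z)\asymp h^{-2-\alpha}$. By \eqref{low} and the sub-mean value inequality in $z$,
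\[
\int_\D\frac{h^{2-\alpha}(1-|w|^2)^3}{|1-\bar w\lambda|^4}\,|(v\otimes\kappa)'(w)|^2\,dA(w)\le CB^2 .
\]
By \eqref{logsub},
\[
|(v\otimes\kappa)'(w)|\ge c\,\frac{|v(w)||\kappa(w)|}{1-|w|^2}\ge c|v(w)||\kappa'(w)| .
\]
Hence $|v'(w)||\kappa(w)|\le C|(v\otimes\kappa)'(w)|$, and we obtain the local estimate
\begin{equation}\label{loc}
\int_\D\Big(\frac h{|1-\bar w\lambda|}\Big)^{2-\alpha}|b(\lambda,w)|^{2+\alpha}|v'(w)|^2\,dA(w)\le CB^2 .
\end{equation}

We now remove the first factor in this integral. Let $Q=\{w:\eps_0|1-\bar w\lambda|<h\}$. By Lemma \ref{lpos} and \eqref{size},
\[
c|b(\lambda,w)|^{2+\alpha}\le\Lambda_\alpha(\lambda,w)+C|b(\lambda,w)|^{2+\alpha}\mathbf 1_Q(w)+L(\lambda,w).
\]
Integrate this against $|v'|^2dA$. By Lemma \ref{lid}, the first term on the right contributes $|x(\lambda)|^2-\no v_\alpha^2$, and $|x(\lambda)|\le CB$. The other two terms contribute at most $CB^2$ by \eqref{loc}; for the term $L$ we also use the subharmonicity of $|v'|^2$. Thus
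\[
\no v_\alpha^2+\int_\D|b(\lambda,w)|^{2+\alpha}|v'(w)|^2\,dA(w)\le CB^2 .
\]
Finally, Lemma \ref{lid} at the point $r\lambda$, together with \eqref{size} and \eqref{rad}, gives $|v(r\lambda)|^2\le CB^2$.
\end{proof}

\subsection{Construction of the generators}

We replace $P_\phi$ by the Cauchy transform
\[
\CC\omega(\lambda)=\int_\D\frac{\omega(z)}{z-\lambda}\,dA(z),
\]
a standard tool in the study of the index (see for instance \cite{ARS2}). For smooth integrable $\omega$, it is smooth in $\D$ and $\bar\partial\CC\omega=-\omega$. Let $U_h=\{1-h<|\lambda|<1\}$. The integral of $|z-\lambda|^{-1}$ over $z\in\D$ is bounded, and its integral over $\lambda\in U_h$ is at most $Ch\log(e/h)$. By H\"older's inequality,
\begin{equation}\label{cauchy}
\no{\CC\omega}_{L^s(U_h)}\le C\big(h\log(e/h)\big)^{1/s}\no\omega_{L^s},\qquad1\le s<\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{tA}]
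As before, we may assume that $N<\infty$, and it suffices to find at most $N$ generators. Let $q$ be the exponent conjugate to $p$. Fix $0<\beta<\alpha<1$ and $\gamma$ with
\[
\frac1p<\gamma<\frac{1+\beta}2 .
\]
Choose $(f_j)$ with dense span in $E$ and $\sum\no{f_j}_{L^p}<\infty$. Put $f=(f_j)$, an $\ell^2$-valued function with $|f|\in L^p$. Let $E^\perp$ be the set of $\phi$ such that $\bar\phi\in A^q$ and $\int g\phi\,dA=0$ for all $g\in E$. Since $(A^p)^*=A^q$ (see \cite{HKZ}), a function in $A^p$ that is annihilated by $E^\perp$ belongs to $E$.

For $\phi\in E^\perp$ the function $x_\phi=\CC(\phi f)-(\CC\phi)f$ is analytic. The functionals $g\mapsto g(\lambda)$ and $g\mapsto\CC(\phi g)(\lambda)$ vanish on $(z-\lambda)E$. So, by \eqref{fred}, $f$ and all the $x_\phi$ lie in a bundle $\SB$ of rank at most $N$.

\smallskip
\textit{Step 1: the coordinates of $G^{-1}f$ generate a subspace containing $E$.} Integral means increase with the radius. Hence $M_1(r,f\circ\varphi_\lambda)\le CB(\lambda)(1-r)^{-\gamma}$, where
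\[
B(\lambda)=\int_\D|f\circ\varphi_\lambda|(1-|z|^2)^{\gamma-1}dA
=\int_\D\frac{(1-|\lambda|^2)^{1+\gamma}(1-|z|^2)^{\gamma-1}}{|1-\bar\lambda z|^{2+2\gamma}}|f(z)|\,dA(z).
\]
The operator with this kernel is bounded on $L^p(dA)$ when $\gamma>1/p$ \cite[Theorem 1.9]{HKZ}. So $B\in L^p$. By Proposition \ref{pmax}, $f=GF$ and
\[
|F|+\sup_{0<r<1}|G_rF|\le CB\qquad\text{in }\D .
\]
Thus the coordinates $F_1,\dots,F_n$ of $F$, where $n\le N$, belong to $A^p$. By dominated convergence, $G_rF\to f$ in $L^p$. Therefore $E\subset[F_1,\dots,F_n]$.

\smallskip
\textit{Step 2: the $F_i$ belong to $E$.} Fix $\phi\in E^\perp$ and put $\xi=\CC(\phi f)$. For $\lambda\in\D$ write $\varphi=\varphi_\lambda$, and set
\[
k(z)=(1-\bar\lambda z)^4,\qquad g=f\circ\varphi,\qquad\psi=k\,|\varphi'|^2\,(\phi\circ\varphi).
\]
Then $|\psi|=(1-|\lambda|^2)^2|\phi\circ\varphi|$ is subharmonic, so $|\CC\psi(0)|\le C\no\psi_{L^q}$. For $\mu\in\D$, the function
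\[
z\mapsto\frac{k(\varphi(z))}{\varphi(z)-\mu}-\frac{k(\mu)\varphi'(\mu)}{z-\varphi(\mu)}
\]
is analytic near $\overline\D$. Its integral against $\phi f\,dA$ is therefore zero. After a change of variables, this says that $\CC(\psi g)=k\varphi'\cdot(\xi\circ\varphi)$.

Consider the analytic function
\[
y=\CC(\psi g)-\big(\CC\psi-\CC\psi(0)\big)g .
\]
At every point, $y\circ\varphi$ is a linear combination of $x_\phi$ and $f$. So $y\circ\varphi\in\SB$. Moreover $y(0)=-(1-|\lambda|^2)\xi(\lambda)$. By H\"older's inequality and \eqref{cauchy} with $s=1$ and $s=q$,
\[
M_1(1-h,y)\le\frac Ch\int_{U_h}|y|\,dA\le Ch^{-1/p}\log\frac eh\,\no g_{L^p}\no\psi_{L^q}\le Ch^{-\gamma}\no g_{L^p}\no\psi_{L^q}.
\]
Apply Proposition \ref{pmax} to $y\circ\varphi$. It shows that $\xi(\lambda)=G(\lambda)\eta(\lambda)$ for a unique $\eta(\lambda)\in\WW$, and that
\begin{equation}\label{eta}
|\eta(\lambda)|\le C(1-|\lambda|^2)\no{f\circ\varphi_\lambda}_{L^p}\no{\phi\circ\varphi_\lambda}_{L^q}.
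\end{equation}

By dominated convergence, as $r\to1$,
\[
\int_\T(1-r^2)\no{f\circ\varphi_{r\zeta}}_{L^p}^p\,dm(\zeta)\le C\int_\D|f(z)|^p\frac{(1-r)^3}{(1-r|z|)^3}\,dA(z)\longrightarrow0 .
\]
The same holds with $\phi$ and $q$ in place of $f$ and $p$. So \eqref{eta} and H\"older's inequality give $M_1(r,\eta)\to0$.

Finally, $G\big(\eta-(\CC\phi)F\big)=x_\phi$ is analytic. Since $G$ is analytic and injective on the finite dimensional space $\WW$, the function $\eta-(\CC\phi)F$ is analytic too. Hence $\bar\partial\eta=-\phi F$, and Stokes' formula gives
\[
\Big|\int_{|z|<r}\phi F\,dA\Big|\le M_1(r,\eta)\longrightarrow0 .
\]
Thus every $\phi\in E^\perp$ annihilates $F_1,\dots,F_n$. These functions therefore belong to $E$, and $E=[F_1,\dots,F_n]$.
\end{proof}

\end{document}
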